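\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\sort}{\mathrm{sort}}
\title{Triangulating a Polygon with an Optimal Number of I/Os}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many block transfers (I/Os) are needed to triangulate a polygon with $n$ vertices, given in boundary order, on a machine with memory size $M$ and block size $B$. Arge, Vengroff, and Vitter (1995) achieved the sorting bound $O(\sort(n))$ and asked whether $O(n/B)$ I/Os suffice for a simple polygon. We show that they do. Our algorithm is deterministic, runs in $O(n)$ time, is cache-oblivious, and needs only a constant number of blocks of memory.

For a polygon with $h$ holes, Chan (2026) obtained the optimal time bound $O(n+h\log h)$. We show that the I/O complexity is $\Theta(n/B+\sort(h)+\min\{h,\sort(n)\})$, provided that $M/B\ge(B\log n)^\gamma$ for some constant $\gamma>0$. The upper bound is again deterministic. The lower bound treats vertices as indivisible, and its last term has no counterpart in internal memory.
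\end{abstract}

\section{Introduction}

Chazelle~\cite{Chazelle} showed that a simple polygon with $n$ vertices can be triangulated in $O(n)$ time, so that triangulation is easier than sorting. Dallant and Iacono~\cite{DI} have recently simplified his algorithm. For a polygon with $h$ holes, Chan~\cite{Chan} improved the bounds of Bar-Yehuda and Chazelle~\cite{BC} to the optimal $O(n+h\log h)$.

In this paper we ask whether triangulation remains easier than sorting when the polygon does not fit in memory. In the external-memory model~\cite{AV}, data moves between a disk and a memory of $M$ words in blocks of $B$ words, and the cost is the number of transfers, or \emph{I/Os}. Reading $n$ words costs $\Theta(n/B)$, and sorting them costs $\Theta(\sort(n))$, where
\[ \sort(n)=\lceil n/B\rceil\cdot\max\{1,\log_{M/B}(n/B)\}. \]
In 1995, Arge, Vengroff, and Vitter~\cite{AVV} gave a triangulation algorithm using $O(\sort(n))$ I/Os. They asked whether a simple polygon given in boundary order can be triangulated with $O(n/B)$ I/Os. We know of no later improvement, even with randomization.

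\paragraph{Main results.}
\begin{enumerate}
\item A simple polygon can be triangulated deterministically in $O(n)$ time and $O(n/B)$ I/Os (Theorem~\ref{thm:simple}). The algorithm is cache-oblivious~\cite{FLPR}: it does not know $M$ or $B$. It makes no tall-cache assumption such as $M\ge B^{1+\gamma}$, without which even matrix transposition can need more than $O(n/B)$ I/Os~\cite{AV}.
\item If $M/B\ge(B\log n)^\gamma$ for a constant $\gamma>0$, a polygon with $h$ holes can be triangulated deterministically with
\[ O\big(n/B+\sort(h)+\min\{h,\sort(n)\}\big) \]
I/Os (Theorem~\ref{thm:holes}). This is optimal when vertices are indivisible (Theorem~\ref{thm:lower}).
\end{enumerate}
The obvious translation $O(n/B+\sort(h))$ of Chan's bound is therefore unattainable in that model. For example, take $B=\log^2n$, $M=B^2$, and $h=n/\log n$. Then Chan's algorithm runs in linear time and $\sort(h)=O(n/B)$, yet triangulation takes as many I/Os as sorting the whole input.

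\paragraph{Previous approaches.}
The known external-memory algorithms~\cite{AVV,CFMMR} apply to arbitrary segments, so they cannot beat sorting. Chazelle's algorithm uses the boundary order. It builds coarse visibility maps of ever longer subchains, and then uses them to refine a map of the whole polygon. The analysis of Dallant and Iacono suggests that this plan is I/O-efficient when $M$ is a large power of $B$. For smaller $M$, there are $\Theta(\log B)$ levels of recursion whose subproblems are too large for memory but too small to pay one I/O per step.

For holes, Chan distributes the chains in an interval tree, connects those at each node by Jordan sorting, and extracts an $\eps$-net from each resulting decomposition. Both Jordan sorting and the extraction work edge by edge, whereas we can afford only one I/O per $B$ edges.

\paragraph{Our approach.}
For simple polygons (Section~\ref{sec:simple}) we follow Chazelle's plan. We borrow two ingredients in the form given to them by Dallant and Iacono: ray shooting through a planar separator, and the use of a subchain's map as a guide to which chords to draw. We replace their binary hierarchy and balanced splits by a hierarchy of polynomial fan-out and one multiway splitting procedure. The procedure finds all its chords in a constant number of batches, each served by a constant number of scans. Only $O(1)$ levels of the hierarchy then lie in the troublesome range. The cells we produce resemble the conformal decompositions of Amato, Goodrich, and Ramos~\cite{AGR}.

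For holes (Section~\ref{sec:holes}) we keep the interval tree of~\cite{BC,Chan} and the combination of a net with planar separators from~\cite{EGS,Chan}, but we avoid Jordan sorting. We compute nets only for small groups of subchains. Their union need not be a net for the whole input. A planarity argument shows that, even so, almost every subchain stays within one region of the resulting division.

\paragraph{When there are intersections.}
Chan asks whether $h$ chains with $X$ intersections can be decomposed in $O(n+h\log h+X)$ time. We do not settle that question. Section~\ref{sec:lower} does show that our first result cannot extend in this direction: when $M=O(B)$, a single chain with $O(n)$ intersections can require $\Omega((n/B)\log B)$ I/Os.

\section{Preliminaries}

\paragraph{Model.}
A word holds a real number or an $O(\log n)$-bit integer. We assume $n\ge B$ and $M\ge c_0B$ for a sufficiently large absolute constant $c_0$. A cache-oblivious algorithm is a real-RAM algorithm whose I/Os are counted under optimal replacement. Any computation of $T$ steps costs $O(T)$ I/Os. Each boundary cycle is given as an array of vertices, and the output is a list of triangles with their coordinates. By a symbolic shear, all vertices have distinct $x$-coordinates.

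\paragraph{Walls and foot lists.}
A \emph{wall} is a vertical segment that runs from a vertex through the interior of the polygon to the first edge it meets. The walls cut the polygon into trapezoids. The \emph{foot list} of an edge $e$ contains the vertices whose walls end on $e$, in order along $e$.

\begin{lemma}[after Fournier and Montuno~\cite{FM}]\label{lem:feet}
Given the edges of a polygon, possibly with holes, each followed by its foot list, we can triangulate it cache-obliviously in $O(n)$ time and $O(n/B)$ I/Os.
\end{lemma}
\begin{proof}
In each trapezoid, join the vertex on its left side to the vertex on its right side. This divides it into a part along its top edge and a part along its bottom edge, either of which may be empty. The parts along an edge $e$ form a polygon bounded by $e$ and by the $x$-monotone path through its foot list. Triangulate this polygon by scanning the path with a stack and cutting off each strictly convex corner. Scans and stack operations cost $O(1/B)$ amortized I/Os per item.
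\end{proof}

\paragraph{Planar graphs.}
We use three standard facts.
\begin{enumerate}
\item[(P1)] From a planar graph with $V$ vertices we can remove $O(V/\sqrt r)$ vertices, found in $O(V\log V)$ time, so that each remaining component has at most $r$ vertices~\cite{LT,Fred}.
\item[(P2)] If a simple planar bipartite graph has $d$ vertices on one side, then at most $2d$ vertices on the other side have degree at least~3. This follows from Euler's formula.
\item[(P3)] Fix $d$ interior-disjoint intervals on the boundary of a disk, and cut the disk into cells by disjoint chords. By (P2), at most $2d$ cells meet three or more intervals. By outerplanarity, a family of disjoint curves in the disk joins at most $2d$ pairs of distinct intervals.
\end{enumerate}

\paragraph{Batched problems on segments.}

\begin{lemma}\label{lem:batch}
Given $m$ noncrossing nonvertical segments, each of the following tasks takes $O(\sort(m))$ I/Os deterministically.
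\begin{enumerate}
\item[(a)] Find the segments directly above and below each of $O(m)$ points.
\item[(b)] Rank the segments so that ranks increase upward along every vertical line.
\item[(c)] Given $O(m)$ vertical segments, mark every input segment that meets one of them.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (b) are from~\cite{AVV}. For (c), use (a) to find the lowest and highest segment met by each vertical segment $s$, discarding $s$ if there is none. A segment meets $s$ exactly when its rank lies between those two ranks and its $x$-range contains the abscissa of $s$. The number of vertical segments that it meets is thus a signed sum of four planar dominance counts. All these counts take $O(\sort(m))$ I/Os by distribution sweeping~\cite{GTVV}.
\end{proof}

\section{Triangulating a simple polygon with $O(n/B)$ I/Os}\label{sec:simple}

Let $P$ be a simple polygon. We use a small absolute constant $\eps>0$, fixed in Lemma~\ref{lem:split}, and a constant $m^*$ that is sufficiently large in terms of $\eps$.

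\paragraph{The hierarchy.}
Let $m_0$ be the least power of two that is at least $n$. While $m_i>m^*$, put
\[ k_i=2^{\lceil\eps\log_2m_i\rceil},\qquad m_{i+1}=m_i/k_i. \]
The \emph{nodes of depth $i$} are the consecutive subchains of $m_i$ edges of $P$; the last may be shorter. They form a tree whose leaves have at most $m^*$ edges. Store the tree in preorder, with the edges at the leaves and a fixed-size record of $O(k_i)$ words at each internal node of depth $i$. A subtree rooted at depth $i$ occupies $O(m_i)$ consecutive words. For every $B$, only $O(1)$ depths satisfy $B<m_i\le B^{20}$.

\paragraph{Cells and maps.}
Fix a triangle that contains $P$ in its interior and has a corner $z$ to the left of $P$. The \emph{frame} of a nonroot node $u$ consists of this triangle and the segment from $z$ to the leftmost vertex of $u$. Removing $u$ and its frame from the triangle leaves an open disk $D_u$. Its boundary walk visits both sides of $u$, which we regard as distinct.

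Let $\delta>0$ be infinitesimal. A \emph{chord} of a region is a maximal vertical segment in it that lies on a line $x=x(v)+\delta$ for some vertex $v$. Chords therefore end in the interiors of edges. A \emph{cell} is a component obtained by cutting some $D_u$, or the interior of $P$, along chords. Its boundary consists of chords and arcs. An \emph{arc of depth $i$} is a connected portion of one side of a node of depth $i$, or of one side of a frame edge. If $u$ has depth $i$, then $D_u$ has at most 8 arcs of depth~$i$.

A \emph{map} of an internal nonroot node $u$ of depth $i$ is a subdivision of $D_u$ into $O(k_i)$ cells, each with at most 4 arcs of depth $i+1$, and hence at most 4 chords.

The incidence graph between these cells and the children of $u$ is planar. Apply (P1) to it with $r=k_i^{2/3}$. Let $S_u$ consist of the removed children and the children incident to removed cells. Divide the other children into \emph{groups} according to their components. Then $S_u$ and each group have size $O(k_i^{2/3})$, and two children outside $S_u$ that share a cell are in the same group. The record of $u$ stores its map, $S_u$, the groups, and its leftmost vertex.

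The following is a batched form of the ray-shooting procedure of~\cite{DI}.

\begin{lemma}\label{lem:shoot}
Suppose that maps are known throughout the subtree of a nonroot node $u$ of depth $i$. Given $q$ vertical rays that start inside the triangle and lie on lines $x=x(v)+\delta$, we can find the first point of $u$ after the origin of each ray in $O(qm_i^{3/4})$ time and $O(q\log m_i)$ workspace. If $u$ is internal, the procedure reads its record and makes two left-to-right passes over its children, with at most one recursive call per child in each pass.
\end{lemma}
\begin{proof}
Use brute force at a leaf. Otherwise, the first pass shoots all rays at the children in $S_u$, and we test the frame directly. Consider one ray, and let $y$ be its nearest hit so far. Scan the map for a cell $F$ that has $y$ on its boundary, on the side from which the ray arrives.

The points of $u$ strictly between the origin and $y$ lie on children outside $S_u$. Any two consecutive such points lie on a common cell, and the last one lies on $F$. Hence they all belong to one group, namely the group of those children of $F$ that are not in $S_u$. The second pass shoots each ray at its group, if there is one. We return the nearest point of $u$ found.

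The time per ray satisfies $Q(m_i)=O(k_i^{2/3})\,Q(m_{i+1})+O(k_i)$. Since $k_i$ exceeds a large constant, $Q(m_i)=O(m_i^{3/4})$. Each level of recursion uses $O(q)$ workspace.
\end{proof}

The next lemma is the main step. We use it both to build the maps and to decompose $P$.

\begin{lemma}\label{lem:split}
Let $i$ be an internal depth, and let $D$ be a cell with at most 8 arcs of depth $i$. Suppose that maps are known for all internal proper descendants of the nodes carrying these arcs. Cut the arcs at the endpoints of the nodes of depth $i+1$, obtaining $d=O(k_i)$ arcs. Then we can cut $D$ by at most $4d$ chords into cells with at most 4 arcs of depth $i+1$ each. This takes $O(m_i^{9/10})$ time and $O(m_i^{1/20})$ workspace. If $B<m_i\le B^{20}$, it takes $O(m_i/B)$ I/Os.
\end{lemma}
\begin{proof}
Write $m=m_i$ and $k=k_i$. Give the $d$ arcs distinct \emph{colors}. Call a subcell of $D$ \emph{active} if its boundary has at least three colors. By (P3), there are at most $2d$ active cells at any time.
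\begin{enumerate}
\item Perform the following round for $j=i+1,i+2,\ldots$, as long as $m_j>\max\{k,m^*\}$. At its start, the arcs of the active cells have depth $j$.

Consider each arc of an active cell $C$ that lies on a node $w$. If the arc passes through the leftmost vertex of $w$, cut it there. For each resulting arc $I$, find the endpoints of chords of the map of $w$ that lie in the interior of $I$, on the same side of $w$ as $I$. From each such point, draw a chord of $C$. Its other end is the nearest hit on the nodes and frame edges that carry the arcs of $C$.

Collect the rays of the whole round first, and then apply Lemma~\ref{lem:shoot} to the nodes in memory order.

\item Copy the boundaries of the remaining active cells, reading the tree in memory order, and compute their trapezoids by brute force. In every trapezoid whose left side passes through a vertex $v$, draw the chord on $x=x(v)+\delta$. Each resulting cell has at most one corner at a vertex, so it meets at most four edges. Now every subcell of $D$ has at most four colors.

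\item Erase each new chord whose ends have the same color. Then, for each pair of colors, erase all chords joining them except the two outermost.
\end{enumerate}

A chord with both ends of one color cuts off a region bounded by that color alone. Erasing these chords therefore leaves at most four colors per cell. Afterward, each color meets each cell in a connected arc, since a gap would have to be cut off by such a chord. The region between two chords joining the same two colors has just two arcs, so the second erasure preserves this property. By (P3), at most $4d$ chords remain.

There are $O(1)$ rounds, because $m_j\le m^{(1-\eps)^{j-i}}$. To bound their cost we use the following property, a version of the localization lemma of~\cite{DI}.
\begin{quote}
($*$) After a round, each subcell $C'$ of $C$ meets $I$ in at most 5 connected portions, all on the boundary of one cell $F$ of the map of $w$.
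\end{quote}
To prove it, take points $p,q$ interior to portions of $I$ on $C'$, and join them by a simple path $\pi$ in $C'$. Let $J$ be the part of $I$ between them. Then $\pi$ and $J$ bound a disk in $C$. If a chord of the map of $w$ has an endpoint $x$ in $J$, the chord drawn from $x$ enters this disk and avoids $\pi$. It therefore ends on $J$. Its interior avoids $w$ and the frame of $w$, so it coincides with the chord of the map.

Thus every chord of the map has both ends or neither end in $J$. Because we cut at the leftmost vertex, $J$ is an interval of the boundary walk of $D_w$.So no chord of the map separates $p$ from $q$, and they lie on the same cell $F$. A gap between consecutive portions is cut off by a drawn chord with both ends on $I$. As just seen, such a chord belongs to the map, and it bounds $F$. There are at most 4 of these, which proves ($*$).

Since $F$ has at most 4 arcs, each arc of $C$ contributes at most 40 arcs of depth $j+1$ to $C'$. An arc on a frame edge contributes at most one. Every active cell therefore has $O(k)$ arcs throughout. A round shoots $O(k^3)$ rays, each at $O(k)$ nodes, in $O(k^4m^{3/4})$ total time. Step~2 copies $O(k^3)$ edges. All other work takes $O(k^c)$ time, and the total workspace is $O(k^c)$, for a constant $c\ge5$ independent of $\eps$. Setting $\eps=1/(20c)$ gives the stated time and workspace.

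Now suppose that $B<m\le B^{20}$. We may assume $B\ge m^*$, since otherwise the time bound suffices. The workspace has $O(B)$ words and stays in memory. Outside it, we access at most 8 subtrees of $O(m)$ words each, in $O(1)$ \emph{sweeps}. A sweep visits some nodes of a single depth $j$ in memory order, and either reads them or applies Lemma~\ref{lem:shoot} to them.

We claim that a sweep below a node of depth $a\ge i$ with $m_a>B$ costs $O(m_a/B)$ I/Os. If $m_j\le B$, each visited subtree occupies $O(1)$ blocks and the subtrees are visited in order, so the claim holds. If $m_j>B$, each visit consists of reading a record and making two sweeps at depth $j+1$. The claim follows by downward induction on $j$. The constant grows with each step, but there are only $O(1)$ steps.
\end{proof}

\begin{theorem}\label{thm:simple}
The foot lists and a triangulation of a simple polygon with $n$ vertices can be computed by a deterministic cache-oblivious algorithm in $O(n)$ time and $O(n/B)$ I/Os.
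\end{theorem}
\begin{proof}
The algorithm has three steps.
\begin{enumerate}
\item Lay out the tree and visit it in postorder. At each node find the leftmost vertex. At each internal nonroot node $u$, apply Lemma~\ref{lem:split} to $D_u$ to obtain its map, and compute $S_u$ and the groups.

\item Start with the interior of $P$, a cell with one arc of depth 0. Apply Lemma~\ref{lem:split}, and recurse on the subcells \emph{in the order in which a walk around the parent cell first meets them}. A cell whose arcs lie on leaves has $O(1)$ edges. Find its walls by brute force. With each vertex, record the indices of the edges on which its walls end. This finds all walls, since walls do not cross chords.

\item Scan the boundary with a stack. At a vertex, push its walls that end on later edges, the farther one first. At an edge, pop the walls that end on it. Walls do not cross, so these are on top of the stack and come off in order along the edge. A backward scan handles the walls that end on earlier edges. Merge the two outputs to get the foot lists, and apply Lemma~\ref{lem:feet}.
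\end{enumerate}

Let $C_i$ be the number of cells at depth $i$ in Step~2. Their values of $d$ sum to at most $4C_i+m_0/m_{i+1}$. Hence
\[ C_{i+1}\le17C_i+4m_0/m_{i+1}. \]
We may assume $k_i\ge34$, so $C_i\le8m_0/m_i$ by induction. Steps 1 and 2 thus invoke Lemma~\ref{lem:split} $O(n/m_i)$ times at depth $i$. The total time is $O(n\sum_im_i^{-1/10})=O(n)$.

For the I/O bound, assume $m^*\le B<m_0$, as the other cases are immediate. The layout and Step~3 cost $O(n/B)$. The calls at depths with $m_i>B^{20}$ take $O(n/B^2)$ steps in total. The calls at each of the $O(1)$ depths with $B<m_i\le B^{20}$ cost $O(n/B)$ I/Os by Lemma~\ref{lem:split}.

Let $i$ be the last depth with $m_i>B$. It remains to bound the work below this depth. In Step~1, that work handles subtrees of $O(B)$ words in memory order, and costs $O(n/B)$. Step~2 needs more care: $m_{i+1}$ may be much smaller than $B$, so we cannot pay one I/O per subcell.

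Fix a cell at depth $i$. The list of its subcells fits in $O(1)$ blocks. Cut its arcs into $O(m_i/B)$ \emph{stretches}, each lying on at most $\lfloor B/m_{i+1}\rfloor$ consecutive nodes of depth $i+1$. The subtrees of a stretch occupy $O(1)$ blocks. The whole recursion on a subcell uses only $O(B)$ workspace and the subtrees of the at most four stretches that it meets.

By (P3), $O(m_i/B)$ subcells meet three or more stretches, and we pay $O(1)$ I/Os for each. For the others, keep in memory the first stretch of the current subcell and the most recently used second stretch. The first stretch only moves forward.

Suppose that two subcells both meet exactly the stretches $A$ and $A'$, with $A$ first. Draw a curve through each, from its first arc to $A'$. Any subcell processed between them lies between these curves, so it meets no stretch other than $A$ and $A'$. Thus each pair $(A,A')$ is loaded once, and by (P3) there are $O(m_i/B)$ pairs. Summing over the $O(n/m_i)$ cells at depth $i$ gives $O(n/B)$.
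\end{proof}

\section{When there are holes}\label{sec:holes}

We reduce to Theorem~\ref{thm:simple} by joining each hole to the edge directly above its leftmost vertex. The task is to find these $h$ edges while reading each part of the boundary only $O(1)$ times.

\begin{theorem}\label{thm:holes}
Suppose that $M/B\ge(B\log n)^\gamma$ for a constant $\gamma>0$. A polygon with $n$ vertices and $h\ge1$ holes can be triangulated deterministically with $O(n/B+\sort(h)+\min\{h,\sort(n)\})$ I/Os.
\end{theorem}
\begin{proof}
Lemma~\ref{lem:batch}(a) and one sort give all foot lists with $O(\sort(n))$ I/Os. It therefore suffices to achieve $O(U)$, where $U=n/B+h+\sort(h)$.

Put $\lambda=B\lceil\log n\rceil$. Cut the boundary cycles into $k=O(h+n/\lambda)$ paths, called \emph{pieces}, with at most $\lambda$ edges each. Reading all pieces in any given order costs $O(n/B+k)=O(U)$, and $\sort(k)=O(U)$. By our assumption on $M$, we also have $\sort(m)=O(1+m/B)$ whenever $m\le\lambda^{O(1)}$.

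Place a \emph{query point} infinitesimally to the left of the leftmost vertex of each hole. Steps 1--5 find the edge directly above each query point. Auxiliary vertical lines are placed symbolically so that they avoid the vertices, the query points, and one another.

\begin{enumerate}
\item Sort the extreme $x$-coordinates of the pieces, put a vertical line between every two consecutive distinct values, and arrange these lines in a balanced search tree. Assign each piece to the highest line that it crosses, and choose one crossing point as its \emph{anchor}. There are $O(\log n)=O(\lambda)$ levels. A piece crosses no other line at its own level, and pieces assigned to different lines of one level have disjoint $x$-ranges.

Sort the pieces of each line by anchor. Divide them into \emph{batches} of exactly $\lambda^5$ consecutive pieces, with fewer than $\lambda^5$ \emph{leftover} pieces per line. The \emph{spine} of a batch is the vertical segment spanned by its anchors. Spines are pairwise disjoint.

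\item A batch has at most $\lambda^6$ edges. Rank them by Lemma~\ref{lem:batch}(b), and divide them into at most $\lambda^2$ runs of at most $\lambda^4$ consecutive ranks. Sort each run by left endpoint, and divide it into at most $\lambda^2$ classes of at most $\lambda^2$ consecutive edges. From each class select the edge that extends farthest to the right. Let $R$ be the set of edges selected from all batches. Then $|R|\le k/\lambda$, and:
\begin{quote}
($\dag$) A vertical segment that avoids $R$ meets at most $3\lambda^4$ edges of each batch.
\end{quote}
Indeed, let $x$ be its abscissa. The edges of a batch that it meets are those that span $x$ and have rank in a certain interval. At most two runs lie partly in that interval. In a run that lies wholly in it, a class whose left endpoints are all at or before $x$ contributes nothing, or else its selected edge would be met. A class whose left endpoints are all after $x$ contributes nothing either. At most one class per run remains, so the total is at most $2\lambda^4+\lambda^2\cdot\lambda^2$.

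\item Call a piece \emph{exceptional} if it contains an endpoint of an edge of $R$. The \emph{sites} are the query points and the first vertices of the nonexceptional pieces. Compute the trapezoidal decomposition of the plane induced by $R$. Locate the sites in it by Lemma~\ref{lem:batch}(a) and sorting. Add vertical cuts so that each trapezoid contains at most $\lambda$ sites. There are now $O(1+k/\lambda)$ trapezoids.

Join two trapezoids if they share a vertical segment. The resulting graph is planar and has maximum degree~4. Apply (P1) with $r=\lambda^{14}$, removing nothing if the graph has at most $r$ vertices. Each remaining component, and each removed trapezoid, is a \emph{region}. A \emph{door} is an open vertical segment shared by two trapezoids of different regions. Doors are pairwise disjoint and avoid $R$. Their number is
\[ \Delta=O(k/\lambda^8). \]
The decomposition and the separator take $O(k)$ RAM steps, so we may compute them without regard to blocks.

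\item Sort the sites by region. For each region, read its doors and the pieces whose sites it contains. Use Lemma~\ref{lem:batch} to mark those pieces that meet one of these doors, and to find the nearest of their edges above each query point of the region. Each such subproblem has size $O(\lambda^{16})$.

\item Call a piece \emph{stray} if it is exceptional or marked. With one application of Lemma~\ref{lem:batch}(a), find the nearest edge of a stray piece above every query point. Return the nearer of the answers from Steps 4 and~5.

To see that this is correct, note that the first boundary point above a query lies in the closure of the query's trapezoid. If the piece containing this point is not stray, it avoids $R$ and never leaves the region of its site. That region then contains the query, and Step~4 finds the point.

\item Draw a vertical bridge from the leftmost vertex of each hole to the edge found. Each bridge leads to a cycle that extends farther left, so the bridges connect the cycles in a tree. Opening them into infinitesimal channels produces a simple polygon $P'$ with $O(n)$ vertices. Sort the bridge ends along the cycles, and follow the $O(h)$ portions between them. This writes out $P'$ with $O(U)$ I/Os.

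Compute the foot lists of $P'$ by Theorem~\ref{thm:simple}. The bridges are vertical, so they obstruct no wall. Every wall of the original polygon is therefore either a bridge or a wall of $P'$. Discard the extra walls created by the channels, and copy the $O(h)$ portions of the foot lists back into their original order, inserting the bridges. Finish with Lemma~\ref{lem:feet}.
\end{enumerate}

Every step except Step~5 costs $O(U)$. For Step~5, it suffices to show that there are $O(k/\lambda)$ stray pieces, since they then have $O(k)$ edges.

At most $4|R|=O(k/\lambda)$ pieces are exceptional. A door meets pieces of at most one line per level, so $O(\Delta\lambda^6)=O(k/\lambda^2)$ leftover pieces are marked. Call a batch \emph{leaky} if more than $6\lambda^4$ of its pieces are marked. The batches that are not leaky contain at most $6k/\lambda$ marked pieces in total.

It remains to count the leaky batches. Fix a level. In each marked piece of a leaky batch, choose a \emph{leg}: a subpath that starts at the anchor and stops the first time it meets any door. By ($\dag$), the batch has three legs ending at three different doors. These legs and the spine form a connected set, which we call the \emph{tripod} of the batch. It meets the doors only at the ends of its legs.

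Legs start and end in the interiors of edges, so legs in different pieces are disjoint. Two tripods can therefore meet only where a leg of one crosses the spine of the other. Each edge of a leg crosses at most one spine of the level, so the legs of a tripod cross at most $3\lambda$ such spines. A directed graph with out-degree at most $3\lambda$ can be properly colored with $6\lambda+1$ colors. Hence at least a $1/(6\lambda+1)$ fraction of the tripods are pairwise disjoint.

These tripods and the doors define a planar bipartite graph in which every tripod has degree~3. By (P2), there are at most $2\Delta$ of them. Each level thus has $O(\lambda\Delta)$ leaky batches. Over all $O(\lambda)$ levels, the leaky batches contain $O(\lambda^2\Delta\cdot\lambda^5)=O(k/\lambda)$ pieces, as required.
\end{proof}

\section{Lower bounds}\label{sec:lower}

As usual for I/O lower bounds~\cite{AV}, we treat vertices as \emph{indivisible}. They may be moved and copied, and a triangle or an intersection can be reported only when the vertices defining it are in memory together. In this section, $M$ and $B$ count vertices, and all other bookkeeping is free. The algorithm learns about coordinates through signs of polynomials from a fixed finite set, each evaluated on $O(1)$ vertices in memory. Our algorithms obey these rules if each derived point is represented by the vertices that define it.

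The next lemma uses the division of a computation into epochs from~\cite{HK}. Its use below, to show that prescribed pairs are costly to bring together, is related to the proximate-neighbors bound of~\cite{CGGTVV}.

\begin{lemma}\label{lem:epochs}
Consider a run with $T\ge n/B$ I/Os, where $M\le n$. The vertices can be given weights with total at most $4TB$ such that the following holds. For each integer $d\ge1$, the sequence of addresses read and written determines a set of at most $T(2M/B)^{2d}$ pairs of input blocks. If two vertices of weight at most $d$ are ever in memory together, their input blocks form a pair in this set.
\end{lemma}
\begin{proof}
Divide the run into $\lceil TB/M\rceil$ epochs of at most $M/B$ I/Os. Each epoch sees at most $2M$ vertices. Let the weight of a vertex be the number of epochs that see it.

An epoch obtains vertices from at most $M/B+1\le2M/B$ \emph{sources}: the preceding epoch and, for each block read, the earlier epoch that last wrote it or the original input block. A vertex of weight at most $d$ reaches an epoch from its input block in at most $d$ such steps. At most $(2M/B)^d$ input blocks can reach a given epoch in this way. Take all pairs of these blocks, for every epoch.
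\end{proof}

\begin{theorem}\label{thm:lower}
Suppose that $M\ge B^{1+\gamma}$ for a constant $\gamma>0$, and that $n\ge20h$. Every deterministic algorithm in this model needs $\Omega(n/B+\sort(h)+\min\{h,\sort(n)\})$ I/Os in the worst case to triangulate a polygon with $n$ vertices and $h$ holes.
\end{theorem}
\begin{proof}
Let $T$ be the worst-case number of I/Os. Every vertex must be read, so $T\ge n/B$. We may assume that $M\le n$ and that $h$ exceeds a large constant, since otherwise the claimed bound is $O(n/B)$.

Put $p=\lfloor h/2\rfloor$ and $t=\lfloor n/(2h)\rfloor\ge10$. Take points $a_1,\ldots,a_t$ in order on a strictly concave arc. A \emph{lower hole} is a translate of their convex hull. An \emph{upper hole} is bounded below by a translate $a'_1,\ldots,a'_t$ of the same path, and above by two edges meeting at a high apex. Place $p$ lower holes far apart. For a permutation $\pi$, place the $j$th upper hole just above the $\pi(j)$th lower hole. Add a triangular hole if $h$ is odd, and use the remaining vertices for the outer boundary.

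For $3\le j\le t-2$, the vertex $a_j$ of a lower hole is reflex, so every triangulation has a diagonal at it. If the gap is small enough, this diagonal must end at $a'_{j-1}$, $a'_j$, or $a'_{j+1}$ on the partner hole. Thus the output determines $\pi$. Taking every third $j$, we also see that each pair of partners contains $\Omega(t)$ disjoint pairs of vertices that must meet in memory.

\emph{The term $\sort(h)$.} Number the at most $2M$ vertices of an epoch in order of appearance. Given the earlier history, the behavior of the algorithm during the epoch is determined by the signs of the allowed polynomials on these vertices. By Warren's theorem~\cite{Warren}, there are $M^{O(M)}$ sign patterns. Hence there are $M^{O(TB)}$ different runs, and this must be at least $p!$. Since $\log M=O(\log(M/B))$ and $T\ge h/B$, we get $T=\Omega(\sort(h))$.

\emph{The term $\min\{h,\sort(n)\}$.} We may assume that $T\le p$, and hence $n/B\le p$. We may also assume $p\ge B^8$, since otherwise $n\le B^9$ and $\sort(n)=O(n/B)$. Pad every run to exactly $T$ I/Os and apply Lemma~\ref{lem:epochs}. By averaging, there is a $d=O(TB/n)$ such that, in every run, at least half of the partner pairs contain two vertices of weight at most $d$, one from each hole, that meet in memory. An input block contains vertices of at most $B$ holes. The address sequence therefore determines a set of at most
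\[ Z=pB^2(2M/B)^{2d} \]
pairs of holes that includes at least half of the partner pairs.

If $Z>p^{3/2}$, then $(2M/B)^{2d}>p^{1/4}$. So $d=\Omega(\log_{M/B}(n/B))$, and $T=\Omega(\sort(n))$.

Otherwise, one address sequence serves at most
\[ \binom{\lfloor p^{3/2}\rfloor}{\lceil p/2\rceil}\,\lfloor p/2\rfloor!\ \le\ 2^{O(p)}p^{3p/4} \]
permutations. After renaming the non-input blocks in order of first use, all addresses are at most $2p$, so there are $p^{O(T)}$ address sequences. To serve all $p!$ permutations, we need $T=\Omega(p)=\Omega(h)$.
\end{proof}

Last, we show that self-intersections make a bound like Theorem~\ref{thm:simple} impossible.

\begin{theorem}
For $n\ge\max\{B^2,M\}$, there is a polygonal chain with $\Theta(n)$ vertices and $\Theta(n)$ self-intersections for which reporting the intersections takes $\Omega((n/B)\log_{M/B}B)$ I/Os in this model.
\end{theorem}
\begin{proof}
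Let $s=\lceil\sqrt n\rceil\ge B$. The chain snakes along the $s$ rows of a square grid and then along its $s$ columns, with one vertex between consecutive crossings. A block meets at most two rows and two columns, so each pair of input blocks accounts for $O(1)$ crossings. For some $d=O(TB/n)$, half of the crossings involve only vertices of weight at most $d$. Lemma~\ref{lem:epochs} gives $T(2M/B)^{2d}=\Omega(n)$. Either $T\ge n/\sqrt B$, or $(2M/B)^{2d}=\Omega(\sqrt B)$. Together with $T\ge n/B$, each case gives the bound.
\end{proof}

We leave open the I/O complexity of triangulation with holes when the assumption on $M$ in Theorem~\ref{thm:holes} fails, and whether the bound of that theorem can be attained cache-obliviously.

{\small
\begin{thebibliography}{99}
\bibitem{AV} A. Aggarwal and J. S. Vitter. The input/output complexity of sorting and related problems. \emph{Commun. ACM}, 31(9):1116--1127, 1988.
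\bibitem{AGR} N. M. Amato, M. T. Goodrich, and E. A. Ramos. A randomized algorithm for triangulating a simple polygon in linear time. \emph{Discrete Comput. Geom.}, 26:245--265, 2001.
\bibitem{AVV} L. Arge, D. E. Vengroff, and J. S. Vitter. External-memory algorithms for processing line segments in geographic information systems. \emph{Algorithmica}, 47:1--25, 2007. Preliminary version in ESA 1995.
\bibitem{BC} R. Bar-Yehuda and B. Chazelle. Triangulating disjoint Jordan chains. \emph{Int. J. Comput. Geom. Appl.}, 4(4):475--481, 1994.
\bibitem{Chan} T. M. Chan. Triangulating a polygon with holes in optimal (deterministic) time. arXiv:2603.21617, 2026.
\bibitem{Chazelle} B. Chazelle. Triangulating a simple polygon in linear time. \emph{Discrete Comput. Geom.}, 6:485--524, 1991.
\bibitem{CGGTVV} Y.-J. Chiang, M. T. Goodrich, E. F. Grove, R. Tamassia, D. E. Vengroff, and J. S. Vitter. External-memory graph algorithms. In \emph{Proc. SODA}, 1995.
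\bibitem{CFMMR} A. Crauser, P. Ferragina, K. Mehlhorn, U. Meyer, and E. A. Ramos. Randomized external-memory algorithms for line segment intersection and other geometric problems. \emph{Int. J. Comput. Geom. Appl.}, 11(3):305--337, 2001.
\bibitem{DI} J. Dallant and J. Iacono. Simple linear-time polygon triangulation. arXiv:2612.04591, 2026.
\bibitem{EGS} D. Eppstein, M. T. Goodrich, and D. Strash. Linear-time algorithms for geometric graphs with sublinearly many edge crossings. \emph{SIAM J. Comput.}, 39(8):3814--3829, 2010.
\bibitem{FM} A. Fournier and D. Y. Montuno. Triangulating simple polygons and equivalent problems. \emph{ACM Trans. Graph.}, 3(2):153--174, 1984.
\bibitem{Fred} G. N. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. \emph{SIAM J. Comput.}, 16(6):1004--1022, 1987.
\bibitem{FLPR} M. Frigo, C. E. Leiserson, H. Prokop, and S. Ramachandran. Cache-oblivious algorithms. In \emph{Proc. FOCS}, 1999.
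\bibitem{GTVV} M. T. Goodrich, J.-J. Tsay, D. E. Vengroff, and J. S. Vitter. External-memory computational geometry. In \emph{Proc. FOCS}, 1993.
\bibitem{HK} J.-W. Hong and H. T. Kung. I/O complexity: the red-blue pebble game. In \emph{Proc. STOC}, 1981.
\bibitem{LT} R. J. Lipton and R. E. Tarjan. Applications of a planar separator theorem. \emph{SIAM J. Comput.}, 9(3):615--627, 1980.
\bibitem{Warren} H. E. Warren. Lower bounds for approximation by nonlinear manifolds. \emph{Trans. Amer. Math. Soc.}, 133:167--178, 1968.
\end{thebibliography}
}

\end{document}
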